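\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{lab}[prop]{}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Polynomial isometric embeddings]
{Polynomial isometric embeddings of compact real varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a polynomial version of Nash's isometric embedding theorem.
If $V$ is a nonsingular affine variety of dimension $n$ over $\R$
with $V(\R)$ compact, then every Riemannian metric on $V(\R)$ with
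polynomial coefficients is induced by a polynomial embedding into
$\R^q$, where $q$ is bounded in terms of $n$ alone. For $n\ge2$ the
compactness hypothesis is necessary. We also prove the corresponding
Waring theorem for symmetric differential forms of any even degree.
\end{abstract}

\maketitle

%===================================================================%

\section*{Introduction}

In the 1950s Nash proved two embedding theorems for closed manifolds.
The first \cite{na52}, as completed by Tognoli \cite{to}, says that
such a manifold is diffeomorphic to a nonsingular real algebraic set.
The second \cite{na56} says that each of its Riemannian metrics is
induced by a smooth embedding into a Euclidean space. When can a
single embedding do both? An algebraic submanifold of $\R^q$ inherits
a metric with polynomial coefficients, and the problem is to decide
whether this necessary condition is sufficient. In other words, given
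a metric $g$ with polynomial coefficients on a compact real variety,
one asks for a solution in \emph{polynomials} of the equation
$$g\>=\>df_1^2+\cdots+df_q^2.$$

Several earlier results come close. There are real analytic solutions,
by Nash \cite{na66} and Greene--Jacobowitz \cite{gj}. Gromov obtains
solutions in algebraic functions, that is, in roots of polynomial
equations, with $q$ depending on the metric (\cite{gr86} \S3.1, see
also \cite{gr17}). Jaoui \cite{ja} showed that every metric on a
connected closed manifold is a $C^\infty$ limit of metrics of
nonsingular algebraic submanifolds. For o-minimal structures, the
analogous question is posed by van Vliet \cite{vv} as the \emph{tame
embedding problem}. We have found no answer to the polynomial question
in the literature. The iteration schemes that solve the equation do
not terminate, so they lead out of the polynomial ring. The usual
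Positivstellens\"atze write $g$ as a sum of squares of polynomial
$1$-forms, but there is no reason for these forms to be closed.

We answer the question affirmatively, with a bound on $q$ that depends
neither on the metric nor on the degree of the variety. Varieties are
of pure dimension $n\ge1$, and nonsingular means nonsingular at all
complex points. A \emph{polynomial form of degree $k$} on $V(\R)$ is a
finite sum of symmetric products $a_0\,da_1\cdots da_k$ with
$a_i\in\R[V]$. A \emph{polynomial metric} is a positive definite
polynomial form of degree two. We write $da^k$ for $(da)^k$.

\begin{thmone}
There is an absolute constant $c$ with the following property. Let $V$
be a nonsingular affine variety of dimension $n$ over $\R$ with
$V(\R)$ compact, and let $g$ be a polynomial metric on $V(\R)$. Then
there is a closed embedding $(f_1,\dots,f_q)\colon V\to\A^q$ over
$\R$, with $q\le c^n$, such that $g=df_1^2+\cdots+df_q^2$ on $V(\R)$.
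\end{thmone}

Call a form of degree $2m$ \emph{positive} if at each point it lies in
the interior of the convex cone generated by the $2m$-th powers of
covectors. For $m=1$ this means positive definite. For smooth forms
the following Waring problem was treated by Gromov (\cite{gr86}
\S3.1.4; see \cite{pe} concerning the notion of positivity).

\begin{thmtwo}
Let $V$ be as in Theorem~1, and let $G$ be a positive polynomial form
of degree $2m$ on $V(\R)$. Then $G=df_1^{2m}+\cdots+df_q^{2m}$ on
$V(\R)$, with $f_i\in\R[V]$ and with $q$ bounded in terms of $n$
and~$m$.
\end{thmtwo}

Each theorem is proved in its own section. From Theorem~1 we obtain an
intrinsic description of the closed Riemannian manifolds that are
isometric to algebraic submanifolds (Corollary \ref{regular}). We also
show that every smooth isometric embedding for a polynomial metric
becomes a limit of polynomial ones after adding boundedly many
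coordinates (Corollary \ref{weierstrass}). On a noncompact variety of
dimension at least two, the conclusion of Theorem~1 always fails for
some metric (Proposition \ref{noncompact}). Our bound on $q$ is
exponential in $n$, whereas quadratic bounds hold for smooth maps. We
do not know whether a bound polynomial in $n$ is possible.

%===================================================================%

\section{Proof of Theorem~1}

\begin{lab}
We reserve a small part $\delta g_0$ of the metric, solve the
remaining problem in smooth functions, and approximate the solution by
polynomials. The reserved term then has to absorb the error exactly.
This is the scheme by which Marshall \cite{mar} and
Scheiderer--Wenzel \cite{sw} obtain sums of squares on the strip and
on cylinders. Splitting a metric into a part that is realized
approximately and a part that can be perturbed goes back to
\cite{na56}.

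The difficulty is that a better approximation produces an error of
higher degree. So we need one form $g_0$ that absorbs errors of every
degree $D$, using a number of squares that is independent of $D$, and
at a cost that grows only like a power of~$D$. This is provided by
Proposition \ref{unit}. We prove it first on a torus, and then
transfer it to~$V$.
\end{lab}

\begin{lab}\label{setup}
Let $V$ be as in Theorem~1. We may assume that $X=V(\R)$ is not empty,
so $X$ is a closed $n$-manifold. By generic linear projection we can
regard $V$ as a closed subvariety of $\A^N$ with $N=2n+1$. After
rescaling the coordinates $x_1,\dots,x_N$ we have $|x|^2<\frac12$
on~$X$. For a tuple $f=(f_1,\dots,f_l)$ of real functions we write
$|f|^2=\sum_if_i^2$ and $|df|^2=\sum_idf_i^2$.
\end{lab}

\begin{lab}\label{ring}
It will be necessary to control $|f|^2$ and $|df|^2$ simultaneously.
For a manifold $Y$ let $J(Y)$ be the space of pairs
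$(\varphi,\gamma)$, where $\varphi$ is a smooth function and $\gamma$
is a smooth quadratic differential form on~$Y$. The product
$$(\varphi,\gamma)\cdot(\varphi',\gamma')\>=\>\bigl(\varphi\varphi',\
\varphi\gamma'+\varphi'\gamma+\tfrac12\,d\varphi\,d\varphi'\bigr)$$
makes $J(Y)$ a commutative associative $\R$-algebra with unit $(1,0)$.
For a tuple $f$ of smooth functions put
$$[f]\>=\>\bigl(|f|^2,\,|df|^2\bigr)\>\in\>J(Y).$$
For single functions $a,\,b$ the Leibniz rule gives $[a][b]=[ab]$.
Hence $[f][f']$ is the class of the tuple of all products $f_if'_j$.
Every element $(0,\gamma)$ has square zero, and therefore
\begin{equation}\label{trick}
|f|^2=|f'|^2\quad\Longrightarrow\quad2\,[f][f']\>=\>[f]^2+[f']^2.
\end{equation}
Let $\Sigma_l\subseteq J(X)$ be the set of all $[f]$, where $f$ is a
tuple of at most $l$ polynomial functions on~$X$. This set is stable
under nonnegative scalars, and we have
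$\Sigma_l+\Sigma_{l'}\subseteq\Sigma_{l+l'}$ and
$\Sigma_l\Sigma_{l'}\subseteq\Sigma_{ll'}$.
\end{lab}

\begin{lab}\label{torus}
Let $\T=(\R/2\pi\Z)^N$, and put $e_\alpha=e^{i\alpha\cdot\theta}$ for
$\alpha\in\Z^N$. For a trigonometric polynomial $u$ let $\|u\|$ be the
sum of the absolute values of its coefficients. Fix an integer $D\ge3$
and put
$$B=\{-D,\dots,D\}^N,\quad\Xi=\Bigl\{\xi\in B\colon\sum_j
\bigl(D-|\xi_j|\bigr)\le2\Bigr\},\quad K=9N^2D^2.$$
The set $\Xi$ consists of a small cluster of points at each corner
of~$B$. Its cardinality $2^N\binom{N+2}2$ does not depend on~$D$. Let
$E$ be the complex span of the $e_\alpha$ with $\alpha\in B$. For
complex functions $u,\,v$ on $\T$ we put
$$\langle u,v\rangle\>=\>\bigl(u\bar v,\ du\,d\bar v\bigr)\>\in\>
J(\T)\otimes\C.$$
This pairing is hermitian, and $[u]:=\langle u,u\rangle$ is the class
of the real tuple $(\operatorname{Re}u,\operatorname{Im}u)$.
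\end{lab}

\begin{lem}\label{corners}
There are sesquilinear maps $R_\xi\colon E\times E\to E$, for
$\xi\in\Xi$, such that for all $u,\,v\in E$
$$\langle u,v\rangle=\sum_{\xi\in\Xi}\bigl\langle R_\xi(u,v),\,e_\xi
\bigr\rangle\quad\text{and}\quad\sum_{\xi\in\Xi}\|R_\xi(u,v)\|\le
K\,\|u\|\,\|v\|.$$
\end{lem}

\begin{proof}
It is enough to define the maps on pairs $(e_\alpha,e_\beta)$ with
$\alpha,\,\beta\in B$. Put $\mu=\alpha-\beta$. Since $B$ and $\Xi$ are
invariant under sign changes of the coordinates, we may assume
$\mu\ge0$. (Inequalities between vectors are meant componentwise.) The
expression
$$\pi(\xi)\>=\>\langle e_{\xi+\mu},e_\xi\rangle\>=\>\Bigl(e_\mu,\
e_\mu\,\bigl((\xi+\mu)\cdot d\theta\bigr)(\xi\cdot d\theta)\Bigr)$$
is a polynomial of degree at most two in $\xi\in\Z^N$. Let
$\xi^0=(-D,\dots,-D)$ and $\gamma=\beta-\xi^0\ge0$, so that
$|\gamma|:=\sum_j\gamma_j\le2ND$. Newton's formula with forward
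differences gives
$$\pi(\beta)\>=\>\sum_{0\le\kappa\le\gamma,\ |\kappa|\le2}
\binom\gamma\kappa\,\Delta^\kappa\pi(\xi^0).$$
Expanding the differences we get $\pi(\beta)=\sum_\xi c_\xi\pi(\xi)$,
where the sum is over the $\xi\in\Xi$ with $\xi^0\le\xi\le\beta$, and
$$\sum_\xi|c_\xi|\>\le\>1+2|\gamma|+4\binom{|\gamma|}2\>=\>
1+2|\gamma|^2\>\le\>K.$$
For these $\xi$ we have $\xi^0\le\xi+\mu\le\alpha$, hence
$e_{\xi+\mu}\in E$. Put $R_\xi(e_\alpha,e_\beta)=c_\xi e_{\xi+\mu}$
for them, and $R_\xi(e_\alpha,e_\beta)=0$ for the other $\xi\in\Xi$.
\end{proof}

\begin{lem}\label{torusunit}
Let $a\in E$ be real-valued with $\|a\|\le1$. There are a tuple $u$ of
$\ell:=2^{N+1}\binom{N+2}2+1$ real-valued elements of $E$ and a number
$0<\lambda\le|\Xi|K^2D^2$ such that
$$[a]+[u]\>=\>\lambda\cdot\bigl(N,\,|d\theta|^2\bigr).$$
\end{lem}

\begin{proof}
Put $b=a/K$. Consider the continuous map $w\mapsto w'$ of $E^\Xi$
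given by
$$w'_\xi\>=\>-\frac12\Bigl(R_\xi(b,b)+\sum_{\eta\in\Xi}
R_\xi(w_\eta,w_\eta)\Bigr).$$
If $\sum_\xi\|w_\xi\|\le1/K$, then
$\sum_\xi\|w'_\xi\|\le\frac K2(K^{-2}+K^{-2})=1/K$. So there is a fixed
point $w$, by Brouwer's theorem. By Lemma \ref{corners} it satisfies
$2\sum_\xi\langle w_\xi,e_\xi\rangle=-[b]-\sum_\xi[w_\xi]$. The right
hand side is real, so
$$[b]+\sum_{\xi\in\Xi}[e_\xi+w_\xi]\>=\>\sum_{\xi\in\Xi}[e_\xi]\>=\>
\bigl(|\Xi|,\ \rho\,|d\theta|^2\bigr),\qquad
\rho=\sum_{\xi\in\Xi}\xi_1^2.$$
The last equality uses that $\Xi$ is invariant under signed
permutations of the coordinates. From $1\le|\xi_1|\le D$ we get
$|\Xi|\le\rho\le|\Xi|D^2$. Let $u$ consist of the real and imaginary
parts of the functions $K(e_\xi+w_\xi)$, together with the constant
$K\sqrt{N\rho-|\Xi|}$. The assertion holds with $\lambda=K^2\rho$.
\end{proof}

We will map $X$ to $\T$ by $\theta_j=\arccos x_j$. This introduces the
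functions $z_j=\sin\theta_j=(1-x_j^2)^{1/2}$, which are smooth on $X$
but in general not polynomial. The next two lemmas remove them again,
with control on the number of squares. The first is a theorem of
Mah\'e \cite{mah}, whose short proof we recall.

\begin{lem}\label{mahe}
Let $A$ be a finitely generated $\R$-algebra of dimension at most
$n\ge0$ without real points. Then $-1$ is a sum of $2^{n+1}+n-1$
squares in~$A$.
\end{lem}

\begin{proof}
We may assume that $A$ is reduced, since $1+a$ is the square of a unit
for nilpotent~$a$. For $n=0$ the algebra is a product of copies
of~$\C$. In general its total ring of fractions is a product of
fields, and these are nonreal by the Artin--Lang theorem. In each of
them $-1$ is a sum of $2^n$ squares, by Pfister's theorem \cite{pf}.
So $-a^2=\sigma$, where $a\in A$ is not a zero divisor and $\sigma$ is
a sum of $2^n$ squares in~$A$. By induction, applied to $A/(a)$, we
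have $1+\tau=ab$ with $b\in A$ and with $\tau$ a sum of $2^n+n-2$
squares. Squaring gives $-1=2\tau+\tau^2+\sigma b^2$.
\end{proof}

For $I\subseteq\{1,\dots,N\}$ write $z^I=\prod_{j\in I}z_j$, and put
$L=2^{4N+2n+7}$.

\begin{lem}\label{multiplier}
There is $\nu\in J(X)$ such that $\nu-1\in\Sigma_L$, and such that
$[z^I]\,\nu\in\Sigma_L$ for every subset~$I$, including the empty one.
\end{lem}

\begin{proof}
The polynomial $\varphi=\frac12-|x|^2$ is strictly positive on~$X$.
Put $z_0=\sqrt\varphi$. The algebra $\R[V][t]/(t^2+\varphi)$ has no
real points. Write $-1=\sum_i(b_i+b'_it)^2$ in this algebra, using
Lemma \ref{mahe}. Comparing coefficients gives
$\varphi|b'|^2=1+|b|^2$. The tuples $p=(1,b,b')$ and
$p'=(1,b,\varphi b')$ have at most $2^{n+3}$ entries, and
$$|z_0p|^2\>=\>\varphi(1+|b|^2)+\varphi|b'|^2\>=\>
\varphi^2|b'|^2+1+|b|^2\>=\>|p'|^2.$$
Put $Q=[p][p']$. Both $Q$ and $Q-1$ lie in $\Sigma_{4^{n+3}}$, because
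$p$ and $p'$ have an entry~$1$. By \eqref{trick},
$$[z_0]\,Q\>=\>\tfrac12\bigl([\varphi][p]^2+[p']^2\bigr)\>\in\>
\Sigma_{2\cdot4^{n+3}}.$$

For $1\le j\le N$ let $s_j$ be the tuple consisting of $2^{-1/2}$,
$z_0$ and the $x_i$ with $i\ne j$. Then $|s_j|^2=1-x_j^2=z_j^2$. Let
$S=\prod_j[s_j]$. Using \eqref{trick} again we find
$$[z^I]\,S\>=\>\prod_{j\notin I}[s_j]\cdot\prod_{j\in I}\tfrac12
\bigl([1-x_j^2]+[s_j]^2\bigr).$$
Since $[s_j]=\frac12+[z_0]+\sum_{i\ne j}[x_i]$, this is a polynomial
with nonnegative coefficients, of degree at most $2N$, in the $2N+1$
elements $[z_0]$, $[x_i]$, $[1-x_i^2]$. It has at most
$\binom{4N+1}{2N}\le2^{4N}$ terms. As $[z_0]^2=[\varphi]$, each term
has the form $[a]$ or $[z_0][a]$ with a polynomial~$a$. Consequently
$[z^I]SQ\in\Sigma_L$. For empty $I$ the constant term of the
polynomial is $2^{-N}$. Together with $Q-1\in\Sigma_{4^{n+3}}$ this
shows that $\nu=2^NSQ$ has the required properties.
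\end{proof}

\begin{lab}\label{families}
For $a\in\R[x_1,\dots,x_N]$ let $\deg a$ be the largest of the degrees
in the single variables, and let $\|a\|$ be the norm of the
trigonometric polynomial $a(\cos\theta_1,\dots,\cos\theta_N)$. This is
the sum of the absolute values of the coefficients of $a$ in the basis
of products of Chebyshev polynomials~$T_k$. The Chebyshev polynomials
of the second kind satisfy $\|U_{k-1}\|=k$ and $T_k'=kU_{k-1}$. Hence,
with suprema taken over the cube $[-1,1]^N$,
$$\sup|a|\le\|a\|\le(2\deg a+1)^N\sup|a|,\qquad
\|\partial a/\partial x_j\|\le(\deg a)^2\|a\|,$$
and $\|ab\|\le\|a\|\,\|b\|$.

Consider a family $(a_D)_{D\ge1}$ of polynomials with
$\deg a_D=O(D)$. We call it \emph{moderate} if $\|a_D\|=O(D^j)$ for
some $j$, and \emph{negligible} if $\|a_D\|=O(D^{-j})$ for every~$j$.
The same words are used for families of constants, and coefficientwise
for tuples and for forms on~$\R^N$. The moderate families form a ring
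in which the negligible ones form an ideal. Both classes are stable
under differentiation, so a negligible family tends to zero in
$C^\infty(X)$.

If $F$ is a smooth function on $\R^N$, the Fourier coefficients of
$F(\cos\theta_1,\dots,\cos\theta_N)$ decay faster than any power. The
\emph{truncations} $F_D$ of the Chebyshev series of $F$ at degree $D$
therefore form a moderate family. By the estimates above, each
derivative of $F-F_D$ is $O(D^{-j})$ on the cube, for every~$j$.
\end{lab}

From now on let $r=L(1+2^N\ell)$.

\begin{prop}\label{unit}
There is an $r$-tuple $h$ of polynomials such that $g_0=|dh|^2$ has
the following property. For every moderate family $(a_D)$ of
polynomials there are moderate families of constants $\lambda_D>0$ and
of polynomial $r$-tuples $f_D$ with
$$da_D^2+|df_D|^2\>=\>\lambda_D\,g_0\quad\text{on }X.$$
\end{prop}

\begin{proof}
With $\nu$ from Lemma \ref{multiplier}, the element
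$\sum_j([x_j]+[z_j])\,\nu$ lies in $\Sigma_{2NL}\subseteq\Sigma_r$.
Write it as~$[h]$.

Let $a$ be a polynomial with $\|a\|\le1$ and $\deg a\le D$, where
$D\ge3$. View it as a function on $\T$ by substituting
$x_j=\cos\theta_j$, and put $z_j=\sin\theta_j$ on~$\T$. Lemma
\ref{torusunit} gives
\begin{equation}\label{onT}
[a]+[u]\>=\>\lambda\sum_j\bigl([x_j]+[z_j]\bigr)\quad\text{in }J(\T).
\end{equation}
In particular $|u|^2\le N\lambda$. Using $\cos k\theta_j=T_k(x_j)$ and
$\sin k\theta_j=z_jU_{k-1}(x_j)$ we can write $u=\sum_Iz^Iu_I$, where
each $u_I$ is an $\ell$-tuple of polynomials in~$x$. Their entries
have degree at most $D$ and norm at most
$D^N(2D+1)^N\sqrt{N\lambda}$. Now average \eqref{onT} over the $2^N$
sign changes $\theta_j\mapsto\pm\theta_j$. The function $a$ and the
right hand side are invariant, and the $z^Iu_I$ transform by distinct
characters. So the cross terms cancel, and we get
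$$[a]+\sum_I[z^I][u_I]\>=\>\lambda\sum_j\bigl([x_j]+[z_j]\bigr).$$
Pull this identity back to $X$ by $\theta_j=\arccos x_j$, and multiply
it by~$\nu$. The result is
$$[a]+(\nu-1)[a]+\sum_I\bigl([z^I]\,\nu\bigr)[u_I]\>=\>\lambda\,[h].$$
By Lemma \ref{multiplier}, the terms after the first add up to $[f]$
for an $r$-tuple $f$ of polynomials. Each entry of $f$ is the product
of a fixed polynomial with $a$ or with an entry of some~$u_I$. Thus
$\deg f=O(D)$, and $\lambda$ and $\|f\|$ are bounded by a fixed
polynomial in~$D$. The second component of the identity reads
$da^2+|df|^2=\lambda g_0$. For a moderate family, apply this to
$a_D/(1+\|a_D\|)$ and rescale.
\end{proof}

Lemmas \ref{signed} and \ref{approx} are stated for forms of any
degree, since we will use them again in Section~2.

\begin{lem}\label{signed}
Let $k\ge2$. Every polynomial form $e$ of degree $k$ on $\R^N$ is a
sum of at most $2^{k+1}\binom{N+k-1}k$ terms $\pm\,da^k$ with
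polynomials~$a$. If $e$ runs through a moderate family, the $a$ can be
chosen in moderate families, with fixed signs.
\end{lem}

\begin{proof}
Fix $\binom{N+k-1}k$ linear forms $y$ such that the $dy^k$ are a basis
of the forms of degree $k$ with constant coefficients. Then $e$ is a
sum of terms $b\,dy^k$ with polynomials~$b$, and
$$b\,dy^k\>=\>d(by)\,dy^{k-1}-\tfrac12\,db\;d(y^2)\,dy^{k-2}.$$
Apply to both products on the right the polarization identity
\[t_1\cdots t_k\>=\>\frac1{2^kk!}\sum_{\sigma\in\{\pm1\}^k}
\sigma_1\cdots\sigma_k\,(\sigma_1t_1+\cdots+\sigma_kt_k)^k.\qedhere\]
\end{proof}

\begin{lem}\label{absorb}
Let $(e_D)$ be a negligible family of quadratic forms on $\R^N$. There
are negligible families of constants $\epsilon_D>0$ and of polynomial
tuples $f_D$, the latter with at most $4N(N+1)r$ entries, such that
$\epsilon_Dg_0+e_D=|df_D|^2$ on~$X$.
\end{lem}

\begin{proof}
Let $\eta_D$ be $2^{-D}$ plus the sum of the norms of the coefficients
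of~$e_D$. Then $(\eta_D)$ and $(\sqrt{\eta_D})$ are negligible, and
$(e_D/\eta_D)$ is moderate. Decompose $e_D/\eta_D$ as in Lemma
\ref{signed}. By Proposition \ref{unit}, each negative term $-da_D^2$
becomes a sum of $r$ squares of differentials of moderate families
after adding a moderate multiple of~$g_0$. Add up and multiply
by~$\eta_D$.
\end{proof}

\begin{lem}\label{approx}
Let $G$ be a polynomial form of degree $k$ with $G=\sum_{i=1}^pdF_i^k$
on $X$, where $F\colon X\to\R^p$ is smooth. There are polynomial
$p$-tuples $F_D$ converging to $F$ in $C^\infty(X)$, and a negligible
family $(e_D)$ of forms of degree $k$ on $\R^N$, such that
$$G\>=\>\sum_{i=1}^pdF_{i,D}^k+e_D\quad\text{on }X.$$
\end{lem}

\begin{proof}
Extend $G$ to a polynomial form and $F$ to a smooth map on~$\R^N$. Let
$P_1,\dots,P_s$ generate the ideal of~$V$. The form $G-\sum_idF_i^k$
vanishes on the tangent bundle of~$X$. We claim that on $\R^N$
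$$G-\sum_idF_i^k\>=\>\sum_jP_j\,\beta_j+\sum_jdP_j\,\beta'_j$$
with smooth forms $\beta_j$ of degree $k$ and $\beta'_j$ of degree
$k-1$. Near a point of $X$ this is clear, because $N-n$ of the $P_j$
are part of a coordinate system and cut out $X$ there. Near any other
point some $P_j$ is invertible. A partition of unity proves the claim.
Now take truncations of $F$ and of the coefficients of $\beta_j$ and
$\beta'_j$, and put
$$e_D\>=\>G-\sum_idF_{i,D}^k-\sum_jP_j\,\beta_{j,D}
-\sum_jdP_j\,\beta'_{j,D}.$$
The coefficients of $e_D$ have degree $O(D)$, and on the whole cube
they decay faster than any power of~$D$. So $(e_D)$ is negligible, by
\ref{families}. The last two sums restrict to zero on~$X$.
\end{proof}

\begin{lab}\label{proofone}
We can now prove Theorem~1. Since $X$ is compact, there is $\delta>0$
such that $G=g-\delta g_0-\delta|dx|^2$ is positive definite on~$X$.
Nash's theorem \cite{na56} states that every closed smooth Riemannian
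$n$-manifold has a smooth isometric embedding into $\R^p$, where
$p=n(3n+11)/2$. Applying it to each component of $X$, we get a smooth
map $F\colon X\to\R^p$ with $G=|dF|^2$. Lemma \ref{approx} gives
$G=|dF_D|^2+e_D$, and Lemma \ref{absorb} gives
$e_D=|df_D|^2-\epsilon_Dg_0$. Fix $D$ so large that
$\epsilon_D\le\delta$. Then
$$g\>=\>\delta\,|dx|^2+|dF_D|^2+|df_D|^2+(\delta-\epsilon_D)\,|dh|^2
\quad\text{on }X.$$
So the polynomial map
$\bigl(\sqrt\delta\,x,\,F_D,\,f_D,\,\sqrt{\delta-\epsilon_D}\,h\bigr)$
induces~$g$. Its first $N$ components generate $\R[V]$, so it is a
closed embedding. It has at most $N+p+4N(N+1)r+r$ components. By the
definitions of $N$, $\ell$, $L$ and $r$, this number is at most $c^n$
for an absolute constant~$c$.
\qed
\end{lab}

\begin{rem}
Nonsingularity at nonreal points was used only to arrange $N=2n+1$.
For any compact nonsingular real algebraic set in $\R^N$, and any
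polynomial metric on it, the same proof gives a polynomial isometric
embedding with $q\le c^N$, for a suitable absolute constant~$c$.
\end{rem}

A \emph{regular} function on a real algebraic set is a quotient of
polynomials whose denominator has no zeros on the set. A metric is
regular if it has regular coefficients.

\begin{cor}\label{regular}
Every regular metric on a compact nonsingular real algebraic set $X$
of dimension $n$ is induced by a biregular map from $X$ onto a
nonsingular algebraic subset of $\R^q$, with $q\le c^n$. Consequently,
a closed Riemannian manifold is isometric to a nonsingular algebraic
subset of a Euclidean space if and only if its metric is regular for
some nonsingular real algebraic structure on the manifold.
\end{cor}

\begin{proof}
Let $W$ be the Zariski closure of~$X$. Let $P$ be a common denominator
of the coefficients of the metric, without zeros on~$X$. Let $P'$ be
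the sum of the squares of generators for the ideal of the singular
locus of~$W$. Then $V=W\smallsetminus\{PP'=0\}$ is a nonsingular
affine variety with $V(\R)=X$, on which the metric is polynomial.
Apply Theorem~1 to~$V$. The ``only if'' part of the last sentence is
obvious.
\end{proof}

\begin{cor}\label{weierstrass}
Let $V$ and $g$ be as in Theorem~1, and let $F\colon V(\R)\to\R^p$ be
any smooth map that induces~$g$. Then $(F,0)\colon V(\R)\to\R^{p+q}$
is a $C^\infty$ limit of polynomial embeddings that induce $g$, where
$q\le c_1^n$ for an absolute constant~$c_1$.
\end{cor}

\begin{proof}
Lemmas \ref{approx} and \ref{absorb} give
$g+\epsilon_Dg_0=|dF_D|^2+|df_D|^2$, where $F_D\to F$, $f_D\to0$ and
$\epsilon_D\to0$. Choose $\delta>0$ such that $g-\delta g_0$ is
positive definite. By Theorem~1 we have $g-\delta g_0=|df|^2$ for a
polynomial embedding~$f$. With
$t_D=\epsilon_D/(\delta+\epsilon_D)$ we get
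$$g\>=\>(1-t_D)\bigl(|dF_D|^2+|df_D|^2\bigr)+t_D\,|df|^2.$$
So the maps
$\bigl(\sqrt{1-t_D}\,F_D,\ \sqrt{1-t_D}\,f_D,\ \sqrt{t_D}\,f\bigr)$
have the required properties.
\end{proof}

\begin{rem}
Theorem~1 does not extend to semidefinite forms. On the product of two
circles consider the polynomial $1$-form
$\omega=d\theta_1+\sqrt2\,d\theta_2$. If $\omega^2=|df|^2$, then $f$
is constant along the dense leaves of $\omega$, which is absurd. The
same example shows that the degree of the embedding cannot be bounded
in terms of $V$ and the degree of~$g$. Otherwise we could take
embeddings of mean zero and bounded degree for the metrics
$\omega^2+\epsilon|d\theta|^2$, and pass to a convergent subsequence
as $\epsilon\to0$.
\end{rem}

Compactness cannot be dropped either, even if we admit rational maps.

\begin{prop}\label{noncompact}
Let $V$ be an irreducible nonsingular affine variety over $\R$ of
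dimension $n\ge2$, with $V(\R)$ not compact. Then there is a
polynomial metric on $V(\R)$ that is not of the form $\sum_idf_i^2$
with $f_i\in\R(V)$.
\end{prop}

\begin{proof}
By Hironaka's theorem, $V$ is open in a nonsingular projective variety
$\overline V$. Since $V(\R)$ is not compact, $\overline V$ has a real
point outside~$V$. Let $t_1,\dots,t_n$ be local parameters at this
point, and put $t=t_1$ and $y_j=t_j/t$ for $j\ge2$. Taylor expansion
embeds $\R(V)$ into $\R(y_2,\dots,y_n)((t))$. The derivations
$\partial=\partial/\partial t$ and $\partial'=\partial/\partial y_2$
of $\R(V)$ act termwise on these series. Let $v$ be the order in~$t$.
The center of $v$ on $\overline V$ is not in $V$, so there is
$P\in\R[V]$ with $v(P)<0$.

For $a\in\R(V)$ we have $v(\partial'a)\ge v(a)$. If $v(a)<0$, then
$v(\partial a)=v(a)-1$. Hence
$v(\partial'a)\ge\min\{0,\,v(\partial a)\}$ in all cases. The residue
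field of $v$ is real, so $v(\sum_ia_i^2)=2\min_iv(a_i)$. It follows
that every form $g=\sum_idf_i^2$ with $f_i\in\R(V)$ satisfies
\begin{equation}\label{growth}
v\bigl(g(\partial',\partial')\bigr)\>\ge\>
\min\bigl\{0,\ v\bigl(g(\partial,\partial)\bigr)\bigr\}.
\end{equation}
Choose $0\ne P'\in\R[V]$ such that $\omega=P'\,dy_2$ is a polynomial
$1$-form, and let $x$ be a tuple of generators of $\R[V]$. Then
$g=|dx|^2+P^{2k}\omega^2$ is a polynomial metric. Here
$g(\partial,\partial)$ is independent of $k$, while
$v(g(\partial',\partial'))\to-\infty$ as $k\to\infty$. So
\eqref{growth} fails for large~$k$.
\end{proof}

%===================================================================%

\section{Proof of Theorem~2}

We keep the notation of Section~1, in particular the form
$g_0=|dh|^2$. In this section, \emph{boundedly many} refers to a bound
that depends only on $n$ and~$m$.

\begin{lab}\label{hilbert}
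We use Hilbert's identity \cite{hi}. For every $p\ge1$ there are
nonzero real linear forms $y_1,\dots,y_s$, with
$s\le\binom{p+2m-1}{2m}$, such that
$$(t_1^2+\cdots+t_p^2)^m\>=\>y_1(t)^{2m}+\cdots+y_s(t)^{2m}.$$
(Integrate $(u\cdot t)^{2m}$ over the unit sphere and apply
Carath\'eodory's theorem.) After an orthogonal change of variables we
may assume that $y_1$ is a multiple of~$t_1$. Substituting $t_i=df_i$
shows that the $m$-th power of $|df|^2$ is the sum of the $s$ forms
$d(y_j(f))^{2m}$.
\end{lab}

The next lemma is the smooth version of Theorem~2, compare
\cite{gr86} \S3.1.4. We deduce it from Nash's theorem in order to have
a bound on the number of terms.

\begin{lem}\label{smoothwaring}
Every positive smooth form $G$ of degree $2m$ on $X$ is a sum of
boundedly many forms $dF^{2m}$ with $F\in C^\infty(X)$.
\end{lem}

\begin{proof}
By Nash's theorem and \ref{hilbert}, it suffices to write $G$ as a sum
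of boundedly many $m$-th powers of smooth Riemannian metrics. Let
$w=\binom{N+2m-1}{2m}$. Choose positive definite constant quadratic
forms $\gamma_1,\dots,\gamma_w$ on $\R^N$ whose $m$-th powers are a
basis of the constant forms of degree~$2m$. This is possible since
every $dy^{2m}$ with $y$ linear is a limit of such powers. Choose
$\delta>0$ such that $G'=G-\delta\sum_i\gamma_i^m$ is still positive
on~$X$.

Let $\epsilon>0$. We measure forms on $X$ by their maximum absolute
value on Euclidean unit tangent vectors. By Carath\'eodory's theorem,
$G'$ agrees at any given point with a sum of $w$ forms $dy^{2m}$ with
$y$ linear. So $X$ has a finite cover by open sets $U$ on each of
which $G'$ is within $\epsilon$ of a sum
$\sum_{j=1}^wdy_{U,j}^{2m}$. After refining the cover, we can divide
it into $n+1$ classes $\mathcal U$ of pairwise disjoint sets. For
example, take the open stars of the vertices in the barycentric
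subdivision of a fine triangulation. Choose smooth functions
$\chi_U\ge0$, supported in $U$, with $\sum_U\chi_U^m=1$. For $\eta>0$
consider the $(n+1)w$ Riemannian metrics
$$g_{\mathcal U,j}\>=\>\eta\,|dx|^2+\sum_{U\in\mathcal U}
\chi_U\,dy_{U,j}^2.$$
As $\eta\to0$, the sum of their $m$-th powers tends uniformly to
$\sum_{U,j}\chi_U^m\,dy_{U,j}^{2m}$. Hence, for small $\eta$, the form
$H=G'-\sum_{\mathcal U,j}g_{\mathcal U,j}^m$ has size at most
$2\epsilon$. Composing $H$ with the orthogonal projections
$\R^N\to T_xX$, we can write $H=\sum_ib_i\gamma_i^m$ with smooth
functions $b_i$ on $X$. They satisfy $|b_i|\le C\epsilon$, where $C$
depends only on the~$\gamma_i$. If $C\epsilon<\delta$, then
$$G\>=\>\sum_{\mathcal U,j}g_{\mathcal U,j}^m+\sum_i
\bigl((\delta+b_i)^{1/m}\gamma_i\bigr)^m$$
is a decomposition of the required kind.
\end{proof}

\begin{lem}\label{absorbwaring}
Let $(e_D)$ be a negligible family of forms of degree $2m$ on~$\R^N$.
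There is a negligible family of constants $\epsilon_D>0$ such that, on
$X$, each $\epsilon_Dg_0^m+e_D$ is a sum of boundedly many $2m$-th
powers of differentials of polynomials.
\end{lem}

\begin{proof}
Let $(a_D)$ be a moderate family. Raise the identity of Proposition
\ref{unit} to the $m$-th power, and apply \ref{hilbert} in $r+1$
variables, with $t_1=da_D$. We get
$$\lambda_D^m\,g_0^m\>=\>\kappa\,da_D^{2m}+\sum_{j\ge2}
d\bigl(y_j(a_D,f_D)\bigr)^{2m}$$
with a fixed constant $\kappa>0$. So $-da_D^{2m}$ becomes a sum of
boundedly many $2m$-th powers of differentials after adding a moderate
multiple of~$g_0^m$. Define $\eta_D$ as in the proof of Lemma
\ref{absorb}, and decompose $e_D/\eta_D$ by Lemma \ref{signed}. Treat
each negative term as just described, add up, and multiply
by~$\eta_D$.
\end{proof}

\begin{lab}
We finish the proof of Theorem~2. Positivity is an open condition and
$X$ is compact, so $G-\delta g_0^m$ is positive for some $\delta>0$.
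By Lemmas \ref{smoothwaring} and \ref{approx},
$$G-\delta g_0^m\>=\>\sum_idF_{i,D}^{2m}+e_D\quad\text{on }X,$$
with boundedly many polynomials $F_{i,D}$ and a negligible
family~$(e_D)$. Take $\epsilon_D$ from Lemma \ref{absorbwaring}, and
fix $D$ with $\epsilon_D\le\delta$. Then
$$G\>=\>\sum_idF_{i,D}^{2m}+\bigl(\epsilon_Dg_0^m+e_D\bigr)
+(\delta-\epsilon_D)\,|dh|^{2m}.$$
The second and third summands are sums of boundedly many $2m$-th
powers of differentials of polynomials, by Lemma \ref{absorbwaring}
and by \ref{hilbert} respectively. This proves the theorem.
\qed
\end{lab}

\begin{rem}
Every sum of forms $df^{2m}$ lies pointwise in the cone used to define
positivity. So the hypothesis of Theorem~2 is the strict version of a
necessary condition. In odd degree $k\ge3$ neither positivity nor
compactness is needed, since the signs in Lemma \ref{signed} can then
be absorbed into the functions.
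\end{rem}

%===================================================================%

\end{document}
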